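\documentclass[12pt]{article}
\usepackage{hyperref,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title{A nearly quadratic cost of homogenizing formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove lower bounds on the cost of making an arithmetic formula homogeneous,
assuming nothing about the homogeneous formula.
Over every field, we give an explicit homogeneous polynomial of degree $s^{o(1)}$
that has a formula of size $s$, while its homogeneous formulas have size $s^{2-o(1)}$.
Thus formulas of size $s$ and degree $k$ cannot be homogenized in size $O(ks)$,
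a possibility raised by Hrube\v{s} and Yehudayoff,
or even in size $k^{O(1)}s^{2-\delta}$ for a fixed $\delta>0$.
We also show that, in characteristic zero and for large $n$, every homogeneous formula for
the elementary symmetric polynomial $S^k_n$ has size $k^{\Omega(\log\log k)}n$,
whether or not it is multilinear.
Both proofs rest on a Chern class computation, which shows that forms of high degree
behave like weighted variables in the presence of almost linearly many other forms.
\end{abstract}

\section{Introduction}

This paper is about the price of homogeneity in arithmetic formulas,
in general and for the symmetric polynomials.
The classical upper bound \cite{Hyafil,VSBR} is the following.

\smallskip
\emph{$(\star)$ \ \ Size $s^{O(\log k)}$ suffices to compute homogeneously
any form of degree $k$ that has a formula of size $s$.}
\smallskip

Hrube\v{s} and Yehudayoff \cite{HY}, following Nisan and Wigderson \cite{NW},
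asked how much of this loss is necessary, and whether the truth could be as low as $O(ks)$.
Better upper bounds are known for small degree.
Raz \cite{Raz} showed that polynomial size suffices when $k=O(\log s)$.
Fournier, Limaye, Srinivasan and Tavenas \cite{FLST} obtained a superpolynomial saving
in characteristic zero when $k=s^{o(1)}$.

To our knowledge, the published lower bounds on this loss all change the model.
The formulas are multilinear or monotone \cite{HY,Shpilka}, or of bounded depth \cite{NW},
or noncommutative \cite{FLST}, or the variables carry weights \cite{FLST}.
The recently announced superpolynomial lower bounds for general circuits
(see the account in \cite{Raz26}) apply to homogeneous and nonhomogeneous computation alike,
and so do not compare the two.

We work with ordinary homogeneous formulas.
We show that the loss is not bounded by any polynomial in $k$,
and that it can be as large as a factor of $s^{1-o(1)}$ when $k=s^{o(1)}$.
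We do not decide whether polynomial size always suffices:
that question, and with it the tightness of $(\star)$, remains open.

\subsection{Results}

A \emph{formula} over a field $\F$ is a rooted tree whose leaves are labelled by variables
or field elements, and whose other nodes are sums and products.
Its \emph{size} is the number of leaves, and its \emph{product-depth} is the maximum number of
products on a path from a leaf to the root.
We write $\wh{\Phi}$ for the polynomial computed by $\Phi$, and $\wh{\Phi}_v$ for the one computed at the node $v$.
A \emph{form} is a homogeneous polynomial; zero is a form of every degree.
A formula is \emph{homogeneous} if all its nodes compute forms.
Logarithms are in base two.

\begin{thm}\label{thm: main}
There is a constant $c>0$ with the following property.
For every sufficiently large $k$ and every $n\geq 1$, there is an explicit form $f_{k,n}$
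of degree at most $k$, with coefficients $0$ and $1$, such that over every field $\F$:
\begin{enumerate}
\item Every homogeneous formula for $f_{k,n}$ has size at least
\[ n\cdot\min\{k^{c\log\log k},\ n/k\}. \]
\item $f_{k,n}$ has a formula of size $O(k^4n)$, of product-depth three if $|\F|>k$.
\end{enumerate}
\end{thm}

Taking $n=\lfloor k^{c\log\log k}\rfloor$, we have $k=n^{\Theta(1/\log\log n)}$, and obtain the separation.

\begin{cor}\label{cor: gap}
Over every field and for infinitely many $s$, some form of degree $s^{O(1/\log\log s)}$
has a formula of size at most $s$ and requires homogeneous formulas of size $s^{2-O(1/\log\log s)}$.
In particular, the bound in $(\star)$ cannot be replaced by $k^Cs^{2-\delta}$ for any constants $C,\delta>0$.
\end{cor}

Our second lower bound concerns $S^k_n=\sum_{i_1<\cdots<i_k}x_{i_1}\cdots x_{i_k}$.
In characteristic zero it has formulas of size $k^{O(1)}n$ (see Section~\ref{sec: nonhom})
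and homogeneous formulas of size $k^{O(\log k)}n$ \cite{HY}.
The lower bound $k^{\Omega(\log k)}n$ of \cite{HY} requires every node to compute a multilinear polynomial.
We remove that requirement, at the price of a smaller exponent and a larger $n$.

\begin{thm}\label{thm: sym}
There are constants $c,C>0$ such that, for sufficiently large $k$ and $n\geq 2^{k^{C\log\log k}}$,
every homogeneous formula for $S^k_n$ over a field of characteristic zero
has size at least $k^{c\log\log k}n$.
\end{thm}

Both terms of the minimum in Theorem~\ref{thm: main} are of the right order for our polynomial.

\begin{thm}\label{thm: ub}
Over every field, $f_{k,n}$ has homogeneous formulas of size $k^{O(\log\log k)}n$ and of size $k^{O(1)}n^2$.
\end{thm}

The starting point of the proofs is due to \cite{FLST}:
a coefficient of a product of generating functions is hard for formulas that are
homogeneous with respect to \emph{weights} on the variables.
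One would like to replace a variable of weight $d$ by a form of degree $d$.
The difficulty is that a formula can take such a form apart.
Lemma~\ref{lem: specialization} shows that doing so is expensive.
That forms of high strength behave like variables is the principle behind the work of
Ananyan and Hochster \cite{AH}, but the bounds there grow far too quickly for our purpose.
We need a bound that is linear in the number of forms and independent of their degrees,
and we get it from intersection theory.
Related geometric arguments have been used to bound the strength of a polynomial \cite{GGIL,CZ}.
The remaining tools are adaptations of known ones:
the counting of leaves block by block \cite{Nechiporuk,Kalorkoti},
the product decomposition of \cite{HY},
and a random colouring from the theory of branching programs \cite{BJS}.

\section{Lower bounds}

Here we prove the first part of Theorem~\ref{thm: main}, and Theorem~\ref{thm: sym}.
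A formula over $\F$ is also a formula over its algebraic closure,
so in this section $\F$ is algebraically closed.

\subsection{Technical estimates}\label{sec: estimates}

Let $k$ be large. Put $\ell=\lfloor(\log k)/2\rfloor$, and let $t$ be the largest integer with $t4^t\leq\ell$.
Thus $t\geq2$ and $t=\Theta(\log\log k)$.
Let $M$ be an integer with $k/(2\ell)\leq M\leq k$; it will be chosen separately for each theorem. Put
\[ m=\lfloor M/\ell\rfloor,\qquad J=\lfloor M/\ell^2\rfloor,\qquad \kappa=\frac{J^{t-1}}{\ell\, t^{\ell}}. \]
Since $\sqrt k\leq J\leq k$ and $t^\ell\leq k^{(\log t)/2}$, we have $k^{(t-3-\log t)/2}\leq\kappa\leq k^t$. Hence
\[ \kappa=k^{\Theta(\log\log k)}. \]
Define
\[ \Omega=\{(j_1,\ldots,j_\ell)\in\Z^\ell:\ j_1+\cdots+j_\ell=M,\ \ m-J<j_i\leq m \text{ for all } i<\ell\}, \]
so that $|\Omega|=J^{\ell-1}$. Let $I_i$ be the set of values taken by the $i$th coordinate.
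For $i<\ell$ we have $|I_i|=J$.
With $j_0=M-(\ell-1)m\in[m,m+\ell-1]$, the last coordinate is $j_\ell=j_0+\sum_{i<\ell}(m-j_i)$.
So $|I_\ell|\leq\ell J$, and all coordinates lie between $1$ and $2M/\ell$.

We say that $\omega=(j_1,\ldots,j_\ell)$ \emph{fits} a sequence $(e_1,\ldots,e_t)$ of positive numbers
if $[\ell]$ has a partition $S_1,\ldots,S_t$ with $\sum_{i\in S_r}j_i=e_r$ for every $r$.

\begin{lem}\label{lem: fit}
At most $t^\ell J^{\ell-t}=|\Omega|/(\ell\kappa)$ elements of $\Omega$ fit a given sequence.
\end{lem}

\begin{proof}
There are at most $t^\ell$ partitions. Fix one; its parts must be nonempty.
Each of the $t-1$ parts that avoid the index $\ell$ determines one of its coordinates from the others.
This leaves $\ell-t$ of the coordinates $j_1,\ldots,j_{\ell-1}$ free.
\end{proof}

\subsection{Forms as weighted variables}

Let $d_1,\ldots,d_\ell$ be positive integers, and write $d_S=\sum_{i\in S}d_i$. Consider the graded algebra
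\[ \Lambda=\F[\eps_1,\ldots,\eps_\ell]/(\eps_1^2,\ldots,\eps_\ell^2),\qquad \deg\eps_i=d_i. \]
It has the basis $\eps_S=\prod_{i\in S}\eps_i$, $S\subseteq[\ell]$.
A homogeneous element of degree $e$ is a combination of the $\eps_S$ with $d_S=e$;
if there is no such $S$, it is zero.

Let $w,u_1,\ldots,u_\ell$ be $n$-tuples of ordinary variables, each variable having degree one, and put
\[ Q_i=\sum_{a=1}^n u_{i,a}\,w_a^{d_i-1}. \]
A homomorphism that sends $Q_i$ to $\eps_i$ cannot in general respect degrees,
since $\Lambda$ need not have elements of degree one.
The next lemma shows that it can do so on any short list of forms chosen in advance.

\begin{lem}\label{lem: specialization}
Let $g_1,\ldots,g_N$ be forms in $w,u_1,\ldots,u_\ell$ of degrees $e_1,\ldots,e_N$, where $N\geq1$ and $2^\ell N<n$.
Then there are $p,v_1,\ldots,v_\ell\in\F^n$ such that the substitution
\[ \varphi:\quad w\mapsto p,\qquad u_i\mapsto\eps_iv_i \]
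satisfies $\varphi(Q_i)=\eps_i$ for all $i$, and $\varphi(g_r)$ is homogeneous of degree $e_r$ for all $r$.
\end{lem}

We use the following standard facts on Chow rings of smooth varieties,
valid in every characteristic \cite[Chapters 1, 3 and 8]{Fulton}.
\begin{enumerate}
\item[(a)] The Chow ring of a projective bundle is generated, over that of the base, by the hyperplane class.
The Chow ring of $(\mathbb{P}^{n-1})^{\ell+1}$ is $\Z[H,V_1,\ldots,V_\ell]/(H^n,V_1^n,\ldots,V_\ell^n)$.
\item[(b)] If $D\subseteq X$ is closed, a class that restricts to zero on $X\setminus D$ is pushed forward from $D$.
\item[(c)] If $\iota:D\to X$ is the inclusion of a smooth divisor, then $\iota_*\iota^*\gamma=[D]\cdot\gamma$.
\item[(d)] If sections of line bundles $L_1,\ldots,L_q$ have no common zero, then $c_1(L_1)\cdots c_1(L_q)=0$.
(This product is the top Chern class of $L_1\oplus\cdots\oplus L_q$, which has a trivial line subbundle.)
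\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem: specialization}]
Let $g_{r,S}$ be the part of $g_r$ that has degree one in $u_i$ for $i\in S$
and degree zero in $u_i$ for $i\notin S$. It has degree $e_r-|S|$ in $w$, and
\[ \varphi(g_r)=\sum_{S\subseteq[\ell]}g_{r,S}(p,v_1,\ldots,v_\ell)\,\eps_S. \]
Call $(r,S)$ \emph{bad} if $g_{r,S}\neq0$ and $e_r\neq d_S$. The number $q$ of bad pairs is less than $n$.
It suffices to find a point at which all the bad $g_{r,S}$ vanish and no $Q_i$ does.
We can then rescale each $v_i$ to make $Q_i$ equal to one.

Let $X=(\mathbb{P}^{n-1})^{\ell+1}$, with coordinates $w,u_1,\ldots,u_\ell$ and
corresponding hyperplane classes $H,V_1,\ldots,V_\ell$.
The polynomial $g_{r,S}$ is a section of a line bundle with first Chern class
\[ \gamma_{r,S}=(e_r-|S|)H+\sum_{i\in S}V_i, \]
and the divisor $D_i=\{Q_i=0\}$ has class $(d_i-1)H+V_i$.
Let $\gamma$ be the product of the $\gamma_{r,S}$ over the bad pairs.

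Suppose that the required point does not exist.
By (d), $\gamma$ restricts to zero on $X\setminus\bigcup_iD_i$.
By (b), it is a sum of classes pushed forward from $D_1,\ldots,D_\ell$.
For every $w\neq0$, the equation $Q_i=0$ is a nontrivial linear equation in $u_i$.
Hence $D_i$ is a $\mathbb{P}^{n-2}$-bundle over the product of the other $\ell$ factors,
with hyperplane class the restriction of $V_i$.
By (a), every class on $D_i$ is restricted from $X$.
So by (c), $\gamma$ lies in the ideal of $\CH^*(X)$ generated by $[D_1],\ldots,[D_\ell]$.

Now apply the ring homomorphism
\[ \theta:\CH^*(X)\to\Z[H]/(H^n),\qquad H\mapsto H,\quad V_i\mapsto-(d_i-1)H. \]
It annihilates every $[D_i]$, and therefore $\gamma$.
But $\theta(\gamma_{r,S})=(e_r-d_S)H$, so $\theta(\gamma)$ is a nonzero integer multiple of $H^q$.
Since $q<n$, this is a contradiction.
\end{proof}

\subsection{Structure of formulas}

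From now on, sums and products have two children, and we allow arbitrary polynomials as labels of leaves.
A \emph{grading} of a formula assigns a nonnegative integer to every node,
so that a sum has the same value as both its children,
and the value of a product is the sum of the values of its children.
A formula is \emph{graded} if it comes with a grading $\deg$ such that each leaf $v$
is labelled by a form of degree $\deg(v)$.
Every node $v$ then computes a form of degree $\deg(v)$.

A homogeneous formula for a nonzero polynomial can be made graded without adding leaves.
Indeed, delete the summands that compute zero.
At every sum, delete the children whose degree differs from that of the sum, since they cancel.
Then split the remaining sums and products into binary ones.
A graded formula stays graded when variables are replaced by linear forms, in particular by zero.

\begin{lem}\label{lem: atoms}
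Let $\Phi$ be a graded formula with $K\geq1$ marked leaves.
Then $\wh{\Phi}$ is computed by a graded formula $\Psi$ whose leaves are the marked leaves
and at most $4K$ further leaves, called \emph{atoms}.
Moreover, the unmarked leaves of $\Phi$ can be divided into \emph{groups} so that:
\begin{enumerate}
\item Each atom belongs to one group and depends only on the variables occurring in that group.
At most two atoms belong to a group.
\item In the left-to-right order of the leaves, each group is the union of at most two
intervals of unmarked leaves.
\end{enumerate}
\end{lem}

\begin{proof}
Call a node \emph{essential} if it is a marked leaf, or if both its children have marked leaves in their subtrees.
There are $2K-1$ essential nodes.
From an essential node $v$, go up to the last node $v'$ before the next essential node,
or to the root if there is none.
The subformulas hanging off this path contain no marked leaves. Their leaves form the group of $v$.
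They lie immediately to the left and to the right of the leaves under $v$, which gives the second property.

By induction along the path, $\wh{\Phi}_{v'}=\alpha\,\wh{\Phi}_v+\beta$,
where $\alpha$ and $\beta$ are forms of degrees $\deg(v')-\deg(v)$ and $\deg(v')$ in the variables of the group.
Replace the path by one product and one sum, with atoms $\alpha$ and $\beta$.
\end{proof}

The next lemma is a version of the decomposition in \cite{HY}.
If $g$ is given as a product of the polynomials at some nodes, and $\rho$ is a grading,
we write $\rho(g)$ for the sum of the values at these nodes.

\begin{lem}\label{lem: products}
Let $\rho$ be a grading of a formula $\Psi$, with value $r>0$ at the root. Then
\[ \wh{\Psi}=h+\sum_{v\in V}f_{v,1}f_{v,2}\cdots f_{v,t}, \]
where:
\begin{enumerate}
\item $V$ is a set of nodes, none below another, and $f_{v,t}=\wh{\Psi}_v$.
\item Each $f_{v,i}$ is a product of polynomials at nodes of $\Psi$, and $\rho(f_{v,i})>r/4^t$.
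In any grading, the values of $f_{v,1},\ldots,f_{v,t}$ add up to the value of the root.
\item $h$ lies in the ideal generated by the labels of the leaves with $\rho>r/4^{t-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Walk down from the root. At a sum, branch to both children.
At a product, move to a fixed child of maximal $\rho$ and record its sibling.
Stop at a leaf or at the first node with $\rho\leq r/4^{t-1}$.
By distributivity, $\wh{\Psi}$ is the sum over all walks of the polynomial at the last node
times the recorded polynomials.
The walks ending in a leaf with $\rho>r/4^{t-1}$ give $h$. Let $V$ be the set of endpoints of the others.

On the walk to $v\in V$, let $v_i$ be the first node with $\rho(v_i)\leq r/4^i$, for $0\leq i\leq t-1$.
So $v_0$ is the root and $v_{t-1}=v$.
A step at most halves $\rho$, hence $\rho(v_i)>r/(2\cdot4^i)$.
For $i<t$, let $f_{v,i}$ be the product of the polynomials recorded between $v_{i-1}$ and $v_i$. Then
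\[ \rho(f_{v,i})=\rho(v_{i-1})-\rho(v_i)>\frac{r}{2\cdot4^{i-1}}-\frac{r}{4^i}=\frac{r}{4^i}. \]
Finally, $\rho(v)>r/(2\cdot4^{t-1})$, and the sum of the $t$ values telescopes in any grading.
\end{proof}

\subsection{The nearly quadratic bound}\label{sec: main}

Let $B=\ell+1$, and take $M=\lfloor(k-\ell)/B\rfloor$ in Section~\ref{sec: estimates}.
For $i\in[\ell]$ and $j\in I_i$, put
\[ L_{i,j}=\sum_{b=1}^nx_{i,j,b},\qquad Q_{i,j}=\sum_{a=1}^nu_{i,j,a}\,w_a^{Bj-1}. \]
The polynomial of Theorem~\ref{thm: main} is
\begin{equation}\label{eq: f}
f_{k,n}=\sum_{(j_1,\ldots,j_\ell)\in\Omega}\ \prod_{i=1}^{\ell}L_{i,j_i}\,Q_{i,j_i}.
\end{equation}
It is a form of degree $BM+\ell\leq k$.
A monomial determines the term it comes from, so the coefficients are $0$ and $1$.

For each $b\in[n]$, the variables $x_{i,j,b}$ form a \emph{block}.
Keeping one block and setting the others to zero gives
\[ F=\sum_{\omega=(j_1,\ldots,j_\ell)\in\Omega}x^\omega\prod_{i=1}^\ell Q_{i,j_i},
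\qquad\text{where } x^\omega=\prod_{i=1}^\ell x_{i,j_i}. \]

\begin{prop}\label{prop: block}
In every graded formula for $F$ whose leaves are variables and field elements,
at least $\min\{\kappa,\,n/2^{\ell+2}\}$ leaves are labelled by $x$-variables.
\end{prop}

\begin{proof}
Mark these leaves, and let $K\geq1$ be their number.
We assume that $K<n/2^{\ell+2}$, and show that $K\geq\kappa$.
Let $\Psi$ be given by Lemma~\ref{lem: atoms}.
It has at most $4K$ atoms, and they are forms in the variables $u,w$.

We first make the degree in $x$ visible at every node.
Let $\rho(v)\in\{0,\ldots,B-1\}$ be the residue of $\deg(v)$ modulo $B$.
Obtain $\Psi'$ from $\Psi$ by replacing each of the following with a leaf labelled zero, of the same degree:
\begin{enumerate}
\item[(i)] every atom with $\rho\neq0$, and
\item[(ii)] every product whose children $v_1,v_2$ satisfy $\rho(v_1)+\rho(v_2)\geq B$.
\end{enumerate}
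Then $\rho$ is a grading of $\Psi'$, with value $\ell$ at the root.
By induction, the polynomial at each node $v$ of $\Psi'$ is homogeneous of degree $\rho(v)$ in the $x$-variables.

Apply Lemma~\ref{lem: products} to $\Psi'$ and $\rho$.
All nonzero leaves have $\rho\leq1\leq\ell/4^{t-1}$, so $h=0$. After discarding zero terms, we have
\begin{equation}\label{eq: decomposition}
\wh{\Psi'}=\sum_{v\in V}f_{v,1}\cdots f_{v,t},\qquad \rho(f_{v,i})>\ell/4^t\geq t.
\end{equation}
Each $v\in V$ computes a polynomial that depends on $x$, so its subtree contains a marked leaf.
These subtrees are disjoint, and hence $|V|\leq K$.

Put $e_{v,i}=(\deg(f_{v,i})-\rho(f_{v,i}))/B$. For each $v$, these numbers are nonnegative and add up to $M$.
Call $v$ \emph{mixed} if they are all positive, and \emph{pure} otherwise.
For a pure $v$, choose $i$ with $e_{v,i}=0$ and set $q_v=f_{v,i}$.
The total degree of $q_v$ equals its degree in $x$.
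Thus $q_v$ is a form in the $x$-variables alone, of degree more than $t$.

\begin{clm}\label{clm: ideal}
If $\omega\in\Omega$ fits $(e_{v,1},\ldots,e_{v,t})$ for no mixed $v$,
then $x^\omega$ lies in the ideal of $\F[x]$ generated by the $q_v$ with $v$ pure.
\end{clm}

\begin{proof}
Let $\omega=(j_1,\ldots,j_\ell)$. Set $u_{i,j,a}=0$ whenever $j\neq j_i$,
and write $u_i$ for the remaining tuple $(u_{i,j_i,a})_a$.
Apply Lemma~\ref{lem: specialization} to the atoms, with $d_i=Bj_i$; this is possible since $2^\ell\cdot4K<n$.
Leaving the $x$-variables unchanged, we obtain a homomorphism $\varphi$ into $\Lambda[x]$ with
\[ \varphi(\wh{\Psi})=\varphi(F)=x^\omega\eps_{[\ell]}. \]
Give the $x$-variables degree one in $\Lambda[x]$.
Every leaf, and therefore every node $v$ of $\Psi$ or $\Psi'$, is mapped to a homogeneous element of degree $\deg(v)$.

All degrees in $\Lambda$ are multiples of $B$.
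So every monomial in the image of $v$ has $x$-degree congruent to $\rho(v)$ modulo $B$, and hence at least $\rho(v)$.
It follows that the nodes in (i) are mapped to zero, and those in (ii) are mapped into the ideal $(x)^B$.
Thus $\varphi(\wh{\Psi'})\equiv\varphi(\wh{\Psi})$ modulo $(x)^B$.
Both sides are homogeneous of degree $\ell<B$ in $x$, so they are equal.

Now apply $\varphi$ to (\ref{eq: decomposition}).
The coefficients of $\varphi(f_{v,i})$ are homogeneous elements of $\Lambda$ of degree $Be_{v,i}$.
If the term of a mixed $v$ has a nonzero image, there are disjoint sets $S_1,\ldots,S_t$ with $d_{S_i}=Be_{v,i}$.
They cover $[\ell]$, because the $e_{v,i}$ add up to $M$. Then $\omega$ fits, contrary to the assumption.
So only pure terms remain. As $\varphi(q_v)=q_v$, the claim follows by taking the coefficient of $\eps_{[\ell]}$.
\end{proof}

It remains to count. Call $\{x_{i,j}:j\in I_i\}$ the $i$th \emph{row}.
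For $S\subseteq[\ell]$, an \emph{$S$-monomial} is a product of one variable from each row in $S$.
Let $q_{v,S}$ be the part of $q_v$ made of $S$-monomials.
Project the identity given by Claim~\ref{clm: ideal} onto the $[\ell]$-monomials.
This shows that $x^\omega$ lies in the linear span of the polynomials $q_{v,S}\cdot\mu$,
where $v$ is pure, $|S|=\deg q_v>t$, and $\mu$ is an $([\ell]\setminus S)$-monomial.
Each pure $v$ contributes at most
\[ 2^\ell\cdot\ell J^{\ell-t}\leq|\Omega|/\kappa \]
such polynomials, and they do not depend on $\omega$.
Distinct monomials are linearly independent.
So the number of $\omega$ covered by the claim is at most $|\Omega|/\kappa$ times the number of pure nodes.
By Lemma~\ref{lem: fit}, the number of remaining $\omega$ is at most $|\Omega|/\kappa$ times the number of mixed nodes.
Therefore $|\Omega|\leq|V|\cdot|\Omega|/\kappa$, and $K\geq|V|\geq\kappa$.
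\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm: main}]
Make the formula graded. By Proposition~\ref{prop: block}, each of the $n$ disjoint blocks
labels at least $\min\{\kappa,n/2^{\ell+2}\}$ leaves.
For large $k$ we have $2^{\ell+2}\leq k$ and $\kappa\geq k^{c\log\log k}$.
\end{proof}

\subsection{Symmetric polynomials}

For $S^k_n$ we divide the formula into groups of leaves, each small relative to $n$,
and arrange that no atom sees more than one of the $\eps_i$.

\begin{proof}[Proof of Theorem~\ref{thm: sym}]
Take $M=k$ in Section~\ref{sec: estimates}, and put
\[ K=\lfloor\kappa/4\rfloor,\qquad R=32K^2\ell^{2K+1},\qquad y=\lceil n\ell^{-K}/4\rceil,\qquad n'=\lfloor y/(2k)\rfloor. \]
Since $K=k^{\Theta(\log\log k)}$, the assumption on $n$, with $C$ large enough, gives $n\geq R$ and $n'>2^\ell\cdot5R$.
Suppose that $S^k_n$ has a graded formula of size $s\leq Kn/2$. We derive a contradiction.

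Mark every $\lceil s/R\rceil$th leaf, starting with the first, and apply Lemma~\ref{lem: atoms}.
Regard each marked leaf as a further atom, in a group of its own.
We get a graded formula $\Psi$ whose leaves are at most $5R$ atoms.
Each group has at most $\max\{1,2s/R\}\leq Kn/R$ leaves.

\begin{clm}\label{clm: colours}
The groups can be coloured with colours $1,\ldots,\ell$ so that, for each $i$,
there is a set $Y_i$ of $y$ variables, each occurring at most $K$ times and only in groups of colour $i$.
\end{clm}

\begin{proof}
At least $n/2$ variables occur at most $K$ times.
Colour the groups independently and uniformly, and let $T_i$ be the number of these variables
that occur only in colour $i$. Its expectation is at least $n\ell^{-K}/2$.
The events for two variables are independent unless the variables share a group.
So the variance of $T_i$ is at most $n\cdot K\cdot Kn/R$. By Chebyshev's inequality,
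\[ \Pr[T_i<n\ell^{-K}/4]\leq16K^2\ell^{2K}/R=1/(2\ell). \]
A union bound over $i$ finishes the proof.
\end{proof}

Every variable occurs in the formula, so the sets $Y_i$ are disjoint.
Set all variables outside $Y=Y_1\cup\cdots\cup Y_\ell$ to zero.
An atom whose group has colour $i$ now depends only on $Y_i$.
Apply Lemma~\ref{lem: products} with $\rho=\deg$:
\begin{equation}\label{eq: sym}
\wh{\Psi}=h+\sum_{v\in V}f_{v,1}\cdots f_{v,t}.
\end{equation}
All the factors have positive degree, and $h$ lies in the ideal generated by the atoms of degree
more than $k/4^{t-1}>2k/\ell$.

Let $Z_v$ be the set of variables of $Y$ that occur in the groups of the atoms under $v$.
A variable of $Y$ occurs in at most $K$ groups, a group has at most two atoms,
and an atom is under at most one $v\in V$. Hence $\sum_v|Z_v|\leq2K\ell y$.
Say that $\omega$ fits $v$ if it fits $(\deg f_{v,1},\ldots,\deg f_{v,t})$.
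By Lemma~\ref{lem: fit} and averaging, there is $\omega=(j_1,\ldots,j_\ell)\in\Omega$ with
\[ \sum_{v:\ \omega\text{ fits }v}|Z_v|\leq\frac{2K\ell y}{\ell\kappa}\leq\frac y2. \]
Set the variables in these $Z_v$ to zero too.
Then $f_{v,t}=0$ whenever $\omega$ fits $v$, since it is a form of positive degree in $Z_v$.

Each $Y_i$ still has at least $y/2\geq n'j_i$ variables. Choose $n'$ disjoint $j_i$-tuples of them.
For $a\in[n']$, replace the $a$th tuple by the linear forms $-\zeta\cdot(w_a+u_{i,a})$,
where $\zeta$ runs over the $j_i$th roots of unity. Set the remaining variables to zero.
The generating function $\sum_rz^rS^r_n=\prod_i(1+zx_i)$ becomes
\begin{equation}\label{eq: gf}
\prod_{i=1}^\ell\ \prod_{a=1}^{n'}\big(1-z^{j_i}(w_a+u_{i,a})^{j_i}\big).
\end{equation}

Let $\varphi$ be given by Lemma~\ref{lem: specialization} for the atoms, with $d_i=j_i$ and $n'$ in place of $n$.
An atom of colour $i$ is mapped to a homogeneous element of $\F+\F\eps_i$.
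It therefore vanishes if its degree exceeds $2k/\ell\geq j_i$, and so $\varphi(h)=0$.
Each $\varphi(f_{v,i})$ is homogeneous of degree $\deg f_{v,i}$,
so the terms of (\ref{eq: sym}) that $\omega$ does not fit are mapped to zero.
The other terms are zero already. Thus $\varphi(\wh{\Psi})=0$.

On the other hand, apply $\varphi$ to (\ref{eq: gf}).
The $i$th factor involves only $\eps_i$, and its coefficient of $\eps_i$ is
\[ -j_iz^{j_i}\sum_av_{i,a}p_a^{j_i-1}+O(z^{j_i+1})=-j_iz^{j_i}+O(z^{j_i+1}). \]
As $j_1+\cdots+j_\ell=k$, the coefficient of $z^k\eps_{[\ell]}$ in the product is $(-1)^\ell j_1\cdots j_\ell\neq0$.
This is the coefficient of $\eps_{[\ell]}$ in $\varphi(\wh{\Psi})$, a contradiction.
Hence $s>Kn/2=k^{\Omega(\log\log k)}n$.
\end{proof}

\section{Upper bounds and separations}

In this section $\F$ is arbitrary, and the parameters are those of Section~\ref{sec: main}.
We write $[z^e]G$ for the coefficient of $z^e$ in $G$.

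\subsection{Nonhomogeneous formulas}\label{sec: nonhom}

We prove the second part of Theorem~\ref{thm: main}, using Ben-Or's interpolation (see \cite{SW}). Let
\[ G_i(z)=\sum_{j\in I_i}z^jL_{i,j}Q_{i,j},\qquad\text{so that}\qquad f_{k,n}=[z^M]\prod_{i=1}^\ell G_i(z). \]
There are at most $2\ell J\leq k$ pairs $(i,j)$, and each $L_{i,j}Q_{i,j}$ has a formula of size $O(kn)$.
For a field element $z$, the product therefore has a formula of size $O(k^2n)$ and product-depth three.
Its degree in $z$ is at most $2M<k$.
If $|\F|>k$, then $f_{k,n}$ is a linear combination of $k$ of its values, which gives size $O(k^3n)$.

If $|\F|\leq k$, interpolate in an extension of degree $r=O(\log k)$ with more than $k$ elements.
Fix a basis over $\F$ that contains $1$.
Each coordinate of $G_i(z)$ is an $\F$-linear combination of the $L_{i,j}Q_{i,j}$.
A coordinate of a product of two factors is a linear combination of $r^2$ products of their coordinates.
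Multiplying the $\ell$ factors and the interpolation coefficient along a balanced tree thus increases
the size by a factor of $r^{O(\log\ell)}=k^{o(1)}$.
The coordinate of $1$ in the result is $f_{k,n}$.
This completes the proof of Theorem~\ref{thm: main}, and so of Corollary~\ref{cor: gap}.

In characteristic zero, $S^k_n$ also has formulas of size $k^{O(1)}n$ \cite{SW}.
Indeed, with $P_j=\sum_ix_i^j$,
\[ S^k_n=[z^k]\sum_{r=0}^k\frac1{r!}\Big(\sum_{j=1}^k\frac{(-1)^{j-1}}{j}z^jP_j\Big)^r, \]
and the polynomial on the right has degree at most $k^2$ in $z$.
By Theorem~\ref{thm: sym}, the symmetric polynomials themselves show that the loss in homogenization
is superpolynomial in $k$.

\subsection{Homogeneous formulas}

\begin{proof}[Proof of Theorem~\ref{thm: ub}]
The coefficient of $z^e$ in a product of $h$ of the $G_i$ is a form of degree $Be+h$.
It is a sum of at most $k$ products of coefficients of the two halves of that product.
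Recursion of depth $\lceil\log\ell\rceil$ gives a homogeneous formula of size $k^{O(\log\ell)}n=k^{O(\log\log k)}n$.

For the second bound we take $Q_{\ell,j}$ apart, and use its powers of $w_a$ to pad the other factors.
For $i<\ell$ and $a\in[n]$, let
\[ G_{i,a}(z)=\sum_{\delta=0}^{J-1}z^\delta\,w_a^{B\delta}\,L_{i,m-\delta}\,Q_{i,m-\delta}. \]
For a field element $z$, every summand has degree $Bm+1$.
Since $j_\ell=j_0+\sum_{i<\ell}(m-j_i)$ on $\Omega$, equation (\ref{eq: f}) can be written as
\[ f_{k,n}=\sum_{a=1}^n\ \sum_{D=0}^{(\ell-1)(J-1)}L_{\ell,j_0+D}\;u_{\ell,j_0+D,a}\;w_a^{Bj_0-1}\cdot[z^D]\prod_{i<\ell}G_{i,a}(z). \]
Extracting the coefficients as in Section~\ref{sec: nonhom} now keeps every node homogeneous,
and the size is $k^{O(1)}n^2$.
\end{proof}

\section{Summary}

The table compares the two models on the polynomials studied here.
The second row is for characteristic zero, and its lower bound is for large $n$.

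\begin{center}
\small
\begin{tabular}{lccc}
 & General & Homogeneous & Homogeneous\\
 & upper bound & lower bound & upper bound\\[0.15cm]
$f_{k,n}$ & $O(k^4n)$ & $n\min\{k^{\Omega(\log\log k)},n/k\}$ & $n\min\{k^{O(\log\log k)},k^{O(1)}n\}$\\[0.1cm]
$S^k_n$ & $k^{O(1)}n$ & $k^{\Omega(\log\log k)}n$ & $k^{O(\log k)}n$ \cite{HY}
\end{tabular}
\end{center}

The method stops at a quadratic gap.
Lemma~\ref{lem: specialization} controls fewer forms than there are variables,
and there are at most as many blocks as variables.
For $f_{k,n}$ this limit is real, by Theorem~\ref{thm: ub}.
A larger gap would need forms that stay expensive after being taken apart several times,
and an argument that can detect this.

We leave two questions.
{\it
\begin{enumerate}
\item Is there a form with a formula of size $s$ whose homogeneous formulas have size $s^{\omega(1)}$,
or at least $s^{2+\delta}$?
\item In characteristic zero, and for $n$ large in terms of $k$,
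does $S^k_n$ have homogeneous formulas of size $k^{O(\log\log k)}n$?
\end{enumerate}
}

\end{document}
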